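\documentclass[12pt,a4paper,abstracton]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Cr}{C^\ast_r}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{applC}{Application C}
\newtheorem*{applD}{Application D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Higher index theory for cohomology classes of subexponential growth and low degree}
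\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We will show that for an arbitrary finitely generated group every cohomology class of subexponential growth and of degree at most three pairs with the $K$-theory of the reduced group $C^\ast$-algebra. So does its product with any number of classes of subexponential growth and of degree at most two. Neither rapid decay nor any other condition on the group is needed.

As applications we will obtain the strong Novikov conjecture for automatic groups of dimension at most three, the homotopy invariance of the higher signatures of all bounded classes of degree three, and new cases of the zero-in-the-spectrum question.
\end{abstract}

\tableofcontents

\section{Introduction}

Connes and Moscovici \cite{CM} showed how a cohomology class of a discrete group $\Gamma$ pairs with the higher indices of elliptic operators, as long as these indices are taken in an uncompleted algebra. The strong Novikov conjecture asks whether the pairing survives the passage to the reduced group $C^\ast$-algebra $\Cr\Gamma$. They proved that it does under two hypotheses: the class has polynomial growth, and the group has the rapid decay property. Engel's theorem on the uniform Roe algebra \cite[Theorem A]{Engel} has the same shape. There polynomial contractibility controls the cocycles, and polynomial volume growth permits the passage from operator norms to absolutely convergent sums.

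The goal of this paper is to remove the second hypothesis altogether for group cohomology in degrees up to three. Let $\mu\colon K_\ast(B\Gamma)\to K_\ast(\Cr\Gamma)$ be the assembly map. We say that $c\in H^\ast(\Gamma;\IC)$ \emph{pairs with} $K_\ast(\Cr\Gamma)$ if there is a homomorphism $I_c\colon K_\ast(\Cr\Gamma)\to\IC$ with
\[I_c(\mu(x))=\langle c,\ch x\rangle\quad\text{for all }x\in K_\ast(B\Gamma).\]

\begin{thmA}
Let $\Gamma$ be any finitely generated group. Let $c_0,\ldots,c_m\in H^\ast(\Gamma;\IC)$ be classes of subexponential growth with $\deg c_0\le3$ and $\deg c_i\le2$ for $i\ge1$.

Then $c_0\cup c_1\cup\cdots\cup c_m$ pairs with $K_\ast(\Cr\Gamma)$.
\end{thmA}

Subexponential growth means that the class is represented by a cocycle whose values on the ball of radius $r$ are bounded by $e^{o(r)}$. This hypothesis cannot be omitted, even in degree two. A recent preprint of OpenAI \cite{OAI} (see also \cite[Section 9.4.2]{Xie}) constructs a finitely generated torsion-free group with a class of degree two that does not pair with $K_0(\Cr\Gamma)$. By Theorem A that class has no representative of subexponential growth.

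Earlier results which assume nothing about the group mostly concern other completions of $\IC\Gamma$. For the maximal $C^\ast$-algebra, the subring generated by the classes of degree at most two was treated by Hanke--Schick \cite{HS}, following Connes--Gromov--Moscovici \cite{CGM} and Mathai \cite{Mathai}. Antonini--Buss--Engel--Siebenand \cite{ABES} extended this to certain exotic completions. By \cite{OAI} these results are false for $\Cr\Gamma$, although for bounded classes of degree two the twisting argument of Gromov \cite{Gromov} does work in the regular representation. Classes of polynomial or subexponential growth were treated in all degrees by Ji--Ogle \cite{JO} and Engel \cite{EngelBanach}, but only for completions whose norm depends on the absolute values of the coefficients. Such results do not pass to $\Cr\Gamma$ without an estimate like rapid decay.

To our knowledge the case of degree three of Theorem A is new even for bounded classes, and even after replacing $\Cr\Gamma$ by the maximal $C^\ast$-algebra.

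After a reduction to the case $\deg c_0=3$ and $\deg c_i=2$, the proof rests on the following diagram, which commutes up to a non-zero constant:
\begin{equation}\label{eq:diagram}
\xymatrix{K_1(B\Gamma)\ar[r]^-{\mu}\ar[d]_{\ch} & K_1(\Cr\Gamma) & K_1(\cB)\ar[l]_-{\cong}\ar[d]^{W}\\
H_{\mathrm{odd}}(\Gamma;\IC)\ar[rr]^-{\langle c_0\cup\cdots\cup c_m,\,-\rangle} & & \IC}
\end{equation}
The Banach algebra $\cB$ is constructed in Section~\ref{sec:algebra}. In contrast to the algebras in \cite{CM,Engel}, it is not a subalgebra of the $C^\ast$-algebra: it maps to $\Cr\Gamma$ with a kernel. It records how an operator responds to certain magnetic fields on $\Gamma$, to first order in each of them. In a high power of an operator only boundedly many factors feel these fields, and all other factors are estimated in operator norm. This is why we never have to take the absolute value of a kernel. The map $W$ comes from a cyclic $1$-cocycle on $\cB$, and Section~\ref{sec:character} computes it on the image of $\mu$.

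Several ingredients are due to others. The use of twisted algebras for classes of degree two goes back to \cite{Gromov,CGM,Mathai}. Quillen \cite{Quillen} explained how cyclic classes of high degree become traces and cyclic $1$-cocycles on nilpotent extensions. Our cocycle is a $1$-trace in the sense of Connes \cite{Connes}, from whom we also take the graph norm. Working in a gauge centred at a base point is familiar from magnetic perturbation theory \cite{Nenciu}. What we add is that for cocycles of subexponential growth the resulting completion has the $K$-theory of $\Cr\Gamma$ and carries the classes of degree three.

In low dimensions Theorem A settles the whole conjecture under an assumption on fillings alone.

\begin{thmB}
Let $\Gamma$ be a group with $H^q(\Gamma;\IQ)=0$ for all $q\ge4$. Assume one of the following:
\begin{enumerate}
\item $\Gamma$ is automatic.
\item $\Gamma$ has a classifying space with finite $3$-skeleton whose universal cover satisfies polynomial isoperimetric inequalities for integral $1$-cycles and $2$-cycles.
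\item $\Gamma$ is finitely presented with subexponential Dehn function, and $H^3(\Gamma;\IQ)=0$.
\end{enumerate}
Then $\mu\colon K_\ast(B\Gamma)\to K_\ast(\Cr\Gamma)$ is rationally injective.
\end{thmB}

We do not know whether automatic groups of dimension three have rapid decay or embed coarsely into Hilbert space, and the proof uses neither property. Next come two consequences for closed manifolds of any dimension. All manifolds in them are connected.

\begin{applC}
Let $M$ be a closed oriented manifold, $f\colon M\to B\Gamma$ a map and $c$ a product as in Theorem A. Then $\langle L(M)\cup f^\ast c,[M]\rangle$ is an oriented homotopy invariant.

In particular, the Novikov conjecture holds for every bounded class of degree three of every discrete group.
\end{applC}

\begin{applD}
Let $M$ be a closed oriented Riemannian manifold. If one of the higher signatures in Application C is non-zero for $\Gamma=\pi_1(M)$, then zero lies in the spectrum of the Laplacian on the $L^2$-forms of the universal cover.

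In particular, this conclusion holds for every symplectically aspherical manifold whose fundamental group has subexponential Dehn function.
\end{applD}

We give no application to positive scalar curvature, since Ma--Wang--Xie--Yu--Zhu \cite{MWXYZ} have shown that it forces all higher $\hat A$-genera to vanish. Their proof uses the curvature itself and not only the invertibility of the Dirac operator.

One would like to have Theorem A in all degrees, and we do not achieve this. Section~\ref{sec:final} explains where the argument stops.

\section{A smooth extension of the reduced group $C^\ast$-algebra}\label{sec:algebra}

\subsection{Cocycles of subexponential growth}

Let $S$ be a finite symmetric generating set of $\Gamma$ with $1\in S$, and let $|x|$ be the word length. We write $C_q$ for the complex vector space with basis $[x_0,\ldots,x_q]$, $x_i\in\Gamma$, equipped with the usual boundary operator $\partial$ and the diagonal left action. A $q$-cochain is an invariant function on $\Gamma^{q+1}$.

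\begin{defn}
A cochain $c$ has \emph{subexponential growth} if for every $\varepsilon>0$ there is $C_\varepsilon\ge0$ with
\[|c(x_0,\ldots,x_q)|\le e^{\varepsilon r+C_\varepsilon}\quad\text{whenever all }|x_i|\le r.\]
A cohomology class has subexponential growth if one of its representatives does.
\end{defn}

The condition is independent of $S$. It is preserved by antisymmetrization, by cup products and by pull-back along homomorphisms. Classes of degree at most one always satisfy it. In degrees two and three we will use the following well-known criterion.

\begin{lem}\label{lem:fillings}
If $\Gamma$ is finitely presented with subexponential Dehn function, then every class of degree two has subexponential growth. Under Assumption~2 of Theorem B, every class of degree at most three has polynomial growth.
\end{lem}

\begin{proof}
Let $X$ be the universal cover of a classifying space with a single vertex and with finite $2$-skeleton, resp.\ finite $3$-skeleton. We define an equivariant chain map $\Phi$ from the integral version of $C_\ast$ to the cellular chains of $X$ by induction on the degree. It sends $[1,x]$ to a shortest edge path from $1$ to $x$. For $q\ge2$ it sends $[1,x_1,\ldots,x_q]$ to a filling of $\Phi\partial[1,x_1,\ldots,x_q]$ of least $\ell^1$-norm. This is a homotopy equivalence of free resolutions.

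Take the word length from the $1$-skeleton and let all $|x_i|\le r$. Then $\|\Phi[x_0,x_1,x_2]\|_1$ is bounded by the value of the Dehn function at $6r$. If a polynomial $P$ bounds both filling functions, then $\|\Phi[x_0,\ldots,x_3]\|_1\le P(4P(6r))$. In the degrees in question an invariant cellular cocycle is bounded, so its composition with $\Phi$ has the claimed growth.
\end{proof}

Until the end of Section~\ref{sec:character} we fix an integer $m\ge0$, an alternating $3$-cocycle $\phi$ and alternating $2$-cocycles $\sigma_1,\ldots,\sigma_m$, all of subexponential growth. Choose constants $C_\varepsilon$ that work for all of them and put $w(r):=\inf_{\varepsilon>0}e^{\varepsilon r+C_\varepsilon}$. Then $w(r)$ bounds the cocycles on the ball of radius $r$. The function $\log w$ is non-negative, non-decreasing and concave, and we have
\begin{equation}\label{eq:weight}
w(r+r')\le w(r)w(r'),\qquad \lim_{r\to\infty}w(r)^{1/r}=1.
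\end{equation}
For $x\in\Gamma$ we abbreviate $w(x):=w(|x|)$.

\subsection{The group of paths}

Let $V:=\ker(\partial\colon C_1\to C_0)$. For a cycle $v=\sum v_{xy}[x,y]\in V$ and $o,o'\in\Gamma$ put
\[\sigma_i(v):=\sum v_{xy}\,\sigma_i(o,x,y),\qquad \phi(o,o';v):=\sum v_{xy}\,\phi(o,o',x,y).\]
A function of the form $(x,y)\mapsto F(y)-F(x)$ sums to zero over $v$. Hence the cocycle identity for $(o,o',x,y)$ shows that $\sigma_i(v)$ does not depend on $o$, and the cocycle identity for $(o,o',o'',x,y)$ gives
\begin{equation}\label{eq:additive}
\phi(o,o'';v)=\phi(o,o';v)+\phi(o',o'';v).
\end{equation}
By invariance, $\sigma_i(\gamma v)=\sigma_i(v)$ and $\phi(\gamma o,\gamma o';\gamma v)=\phi(o,o';v)$ for $\gamma\in\Gamma$.

\begin{defn}
The \emph{group of paths} is
\[G:=\{(p,\gamma)\in C_1\times\Gamma\colon \partial p=[\gamma]-[1]\},\qquad (p,\gamma)(p',\gamma'):=(p+\gamma p',\gamma\gamma').\]
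\end{defn}

It is an extension $0\to V\to G\to\Gamma\to1$, and $(p,\gamma)(v,1)(p,\gamma)^{-1}=(\gamma v,1)$. We regard $G$ as a discrete group and write $\pi\colon\IC G\to\IC\Gamma$ for the quotient map.

The linear functionals on $\IC G$ form a bimodule via $(a\ell b)(c):=\ell(bca)$. For $u\in\Gamma$ define a functional $\ell_u$ by
\begin{equation}\label{eq:ell}
\ell_u(v,1):=\phi(1,u;v)\prod_{i=1}^m\sigma_i(v),\qquad \ell_u(p,\gamma):=0\quad\text{for }\gamma\neq1.
\end{equation}
Note that $\ell_1=0$.

\begin{lem}\label{lem:derivation}
For $g=(p,\gamma)\in G$ and $u\in\Gamma$ we have
\begin{equation}\label{eq:conj}
g\,\ell_u\,g^{-1}=\ell_{\gamma u}-\ell_\gamma.
\end{equation}
The formula $\delta(g):=\ell_\gamma\,g$ defines a derivation on $\IC G$, and $\delta(a)(1)=0$ for all $a\in\IC G$.
\end{lem}

\begin{proof}
Both sides of \eqref{eq:conj} vanish on $G\setminus V$. At $(v,1)$ the left-hand side takes the value $\ell_u(\gamma^{-1}v,1)=\phi(\gamma,\gamma u;v)\prod_i\sigma_i(v)$, so \eqref{eq:conj} follows from \eqref{eq:additive}. For $g'=(p',\gamma')$ we get
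\[\delta(gg')=\ell_{\gamma\gamma'}\,gg'=(\ell_\gamma+g\ell_{\gamma'}g^{-1})\,gg'=\delta(g)g'+g\delta(g').\]
Finally, $\delta(g)(1)=\ell_\gamma(g)$. This vanishes by definition if $\gamma\ne1$, and because of $\ell_1=0$ if $\gamma=1$.
\end{proof}

In other words, $(a,b)\mapsto\delta(a)(b)$ is a cyclic $1$-cocycle on $\IC G$.

\subsection{Weighted representations}

Let $\Lambda:=\IC[t_0,\ldots,t_m]/(t_0^2,\ldots,t_m^2)$, with basis $t_I:=\prod_{i\in I}t_i$ for $I\subset\{0,\ldots,m\}$. For each $s\in S$ define a linear map $\alpha_s\colon C_1\to\Lambda$ by
\[\alpha_s[x,y]:=t_0\,\phi(1,s,x,y)+\sum_{i=1}^m t_i\,\sigma_i(1,x,y).\]
This is the magnetic potential mentioned in the introduction. It is not $\Gamma$-invariant. Let $H$ be the Hilbert space of all functions $\xi=\sum_I\xi_It_I\colon\Gamma\to\Lambda$ with
\[\|\xi\|^2:=\sum_I\big\|w^{-|I|}\xi_I\big\|^2_{\ell^2(\Gamma)}<\infty,\]
and put
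\begin{equation}\label{eq:rho}
\big(\rho_s(p,\gamma)\xi\big)(x):=e^{\alpha_s(xp)}\,\xi(x\gamma).
\end{equation}
We realize $\Cr\Gamma$ on $\ell^2(\Gamma)$ by $(\gamma\xi)(x)=\xi(x\gamma)$.

\begin{lem}\label{lem:rep}
Formula \eqref{eq:rho} defines a representation of $G$ by bounded operators on $H$. For $a\in\IC G$ the operator $\rho_s(a)$ is block triangular with respect to the subsets $I$, and its $I$-th diagonal block is $\pi(a)$ acting on $w^{|I|}\ell^2(\Gamma)$. Moreover, $|\ell_s(a)|\le C\|\rho_s(a)\|$ with $C$ independent of $a$.
\end{lem}

\begin{proof}
Multiplicativity follows from $\alpha_s(xp)+\alpha_s(x\gamma p')=\alpha_s(x(p+\gamma p'))$. Write $\alpha_s(xp)=\sum_it_ia_i(x)$. If all vertices of $p$ lie in the ball of radius $r$, then \eqref{eq:weight} gives
\[|a_i(x)|\le\|p\|_1\,w(r+1)\,w(x).\]
We have $e^{\alpha_s(xp)}=\prod_i(1+t_ia_i(x))$. So the block of $\rho_s(p,\gamma)$ from $I$ to $J$ vanishes unless $I\subset J$, and in that case it sends $\xi_I$ to $x\mapsto\xi_I(x\gamma)\prod_{i\in J\setminus I}a_i(x)$. After multiplication by $w(x)^{-|J|}$ this function is bounded by a constant times
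\[w(x)^{-|I|}|\xi_I(x\gamma)|\le w(\gamma)^{|I|}\,w(x\gamma)^{-|I|}|\xi_I(x\gamma)|.\]
This proves boundedness and the statement about the blocks.

Let $e\in H$ be the characteristic function of $1\in\Gamma$. Then $(\rho_s(p,\gamma)e)(1)$ equals $e^{\alpha_s(p)}$ if $\gamma=1$ and vanishes otherwise. Its coefficient at $t_0\cdots t_m$ is $\ell_s(p,\gamma)$. So $\ell_s$ is a matrix coefficient of $\rho_s$.
\end{proof}

The next estimate is the point where subexponential growth is needed. The size of the balls in $\Gamma$ does not enter it.

\begin{lem}\label{lem:annuli}
Let $b\in M_N(\IC\Gamma)$ be supported in the ball of radius $r\ge1$, and let $k\ge0$. Then, on $\ell^2(\Gamma)^N$,
\[\|w^{-k}\,b\,w^k\|\le3\,w(2r)^k\,\|b\|.\]
Hence the spectral radius of $b$ on $w^k\ell^2(\Gamma)^N$ is at most its spectral radius in $M_N(\Cr\Gamma)$.
\end{lem}

\begin{proof}
Let $P_j$ be the projection onto the annulus $jr\le|x|<(j+1)r$. Then $P_ibP_j=0$ for $|i-j|\ge2$. For $|i-j|\le1$ we have
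\[\|w^{-k}P_i\,b\,P_jw^k\|\le\Big(\frac{w((j+1)r)}{w(ir)}\Big)^k\|b\|\le w(2r)^k\|b\|.\]
For a fixed value of $i-j$ these blocks have mutually orthogonal domains and mutually orthogonal ranges. Summing over the three values of $i-j$ gives the estimate.

Applied to $b^n$ it reads $\|w^{-k}b^nw^k\|\le3w(2nr)^k\|b^n\|$. Now take $n$-th roots and use \eqref{eq:weight}.
\end{proof}

\subsection{The algebra $\cB$ and its $K$-theory}

Let $\cT$ be the norm closure of the image of $\IC G$ under $\bigoplus_{s\in S}\rho_s$. Its dual $\cT^\ast$ is a Banach $\cT$-bimodule, which we regard as a sub-bimodule of the functionals on $\IC G$. By Lemma~\ref{lem:rep} it contains $\ell_s$ for every $s\in S$. By \eqref{eq:conj} we have $\ell_{\gamma s}=\ell_\gamma+g\ell_sg^{-1}$, so induction on the word length shows that it contains all $\ell_u$. Therefore $\delta$ takes its values in $\cT^\ast$.

Equip $\cT\oplus\cT^\ast$ with the sum of the norms and the product $(a,\ell)(a',\ell'):=(aa',a\ell'+\ell a')$. It is a unital Banach algebra in which $\cT^\ast$ is an ideal of square zero.

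\begin{defn}
The algebra $\cB$ is the closure of the image of the homomorphism
\[\IC G\to\cT\oplus\cT^\ast,\qquad a\mapsto\big((\rho_s(a))_{s\in S},\,\delta(a)\big).\]
\end{defn}

We denote elements of $\IC G$ and their images in $\cB$ by the same letter. The first projection makes $\cT^\ast$ a $\cB$-bimodule. The second projection is a bounded derivation $\delta\colon\cB\to\cT^\ast$, which still satisfies $\delta(a)(1)=0$. The diagonal block for $I=\emptyset$ extends $\pi$ to a bounded homomorphism $\pi\colon\cB\to\Cr\Gamma$.

\begin{lem}\label{lem:spectral}
If $a\in M_N(\IC G)$ and $\pi(a)$ is invertible in $M_N(\Cr\Gamma)$, then $a$ is invertible in $M_N(\cB)$.
\end{lem}

\begin{proof}
Let $k\in M_N(\IC G)$. The spectral radius does not change when we pass to a closed subalgebra or divide by a closed ideal of square zero. So the spectral radius of $k$ in $M_N(\cB)$ is the largest spectral radius of the operators $\rho_s(k)$. The spectrum of a block triangular operator lies in the union of the spectra of its diagonal blocks. By Lemmas~\ref{lem:rep} and \ref{lem:annuli}, the spectral radius of $k$ in $M_N(\cB)$ is therefore at most $\|\pi(k)\|$.

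Now choose $b\in M_N(\IC G)$ with $\|1-\pi(ab)\|<1$ and $\|1-\pi(ba)\|<1$. Then $ab$ and $ba$ are invertible in $M_N(\cB)$, and hence so is $a$.
\end{proof}

The following consequence is an instance of a general principle of Lafforgue \cite{Lafforgue} and Nica \cite{Nica}. We include the short proof.

\begin{prop}\label{prop:K}
The map $\pi_\ast\colon K_\ast(\cB)\to K_\ast(\Cr\Gamma)$ is an isomorphism.
\end{prop}

\begin{proof}
By Bott periodicity it suffices to show that $\GL_N(\cB)\to\GL_N(\Cr\Gamma)$ is a weak homotopy equivalence for every $N$. Let $(K,L)$ be a finite simplicial pair, let $F\colon K\to\GL_N(\Cr\Gamma)$ be continuous, and let $F_L\colon L\to\GL_N(\cB)$ be a continuous lift of $F|_L$.

Subdivide finely and attach an element of $M_N(\IC G)$ to every vertex. At a vertex of $L$ take one that is close to the value of $F_L$. At any other vertex take one whose image under $\pi$ is close to the value of $F$. Affine extension gives a map $F'\colon K\to M_N(\IC G)$ such that $F'|_L$ is uniformly close to $F_L$ and $\pi F'$ is uniformly close to $F$.

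By Lemma~\ref{lem:spectral} all values of $F'$ are invertible in $M_N(\cB)$. The straight-line homotopies from $F'|_L$ to $F_L$ and from $\pi F'$ to $F$ stay inside the invertible elements and are compatible under $\pi$. Taking $(K,L)=(S^j,\mathrm{pt})$ and $(K,L)=(D^{j+1},S^j)$ gives surjectivity and injectivity on the $j$-th homotopy group.
\end{proof}

Finally we need the infinitesimal action of $V$. For $v\in V$ the operator $\rho_s(v,1)$ is the exponential of the nilpotent operator of multiplication by $x\mapsto\alpha_s(xv)$, and $\delta(v,1)=0$. So $(v,1)$ is unipotent in $\cB$, and $\hat v:=\log(v,1)\in\cB$ is given by a finite sum.

\begin{lem}\label{lem:log}
The map $v\mapsto\hat v$ is linear. The elements $\hat v$ commute with each other and with all $\ell_u$. We have $\delta(\hat v)=0$, and $g\hat vg^{-1}=\widehat{\gamma v}$ for $g=(p,\gamma)$. Moreover,
\begin{equation}\label{eq:powers}
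\ell_u(\hat v^{\,k})=\begin{cases}(m+1)!\;\phi(1,u;v)\prod_i\sigma_i(v)&\text{if }k=m+1,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lem}

\begin{proof}
The $\cT$-component of $\hat v$ is given by the multiplication operators $\alpha_s(xv)$, and its $\cT^\ast$-component is zero. This gives linearity, commutativity and $\delta(\hat v)=0$. Formula \eqref{eq:conj} with $\gamma=1$ shows that $(v,1)$, and hence $\hat v$, commutes with $\ell_u$. The formula for $g\hat vg^{-1}$ is the logarithm of the corresponding relation in $G$. By \eqref{eq:ell}, the function $t\mapsto\ell_u(e^{t\hat v})=\ell_u(tv,1)$ is homogeneous of degree $m+1$. Comparing coefficients gives \eqref{eq:powers}.
\end{proof}

\section{Mapping the assembly map to cohomology}\label{sec:character}

In this section we will define the map $W$ of Diagram \eqref{eq:diagram} and compute the characteristic class that governs its values on higher indices. Throughout, $Z$ is a compact smooth manifold, possibly with boundary. A sign $\pm$ depends only on the conventions for products.

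\subsection{A character map for bundles of modules}

For a unital Banach algebra $A$ we write $K^\ast(Z;A)$ for the $K$-theory of $C(Z,A)$. The group $K^0(Z;A)$ is generated by smooth bundles of finitely generated projective right $A$-modules. The product induces an isomorphism
\begin{equation}\label{eq:kuenneth}
\big(K^0(Z)\otimes K_0(A)\,\oplus\,K^1(Z)\otimes K_1(A)\big)\otimes\IQ\xrightarrow{\ \cong\ }K^0(Z;A)\otimes\IQ.
\end{equation}
Indeed, it is part of a transformation of cohomology theories on finite complexes which is an isomorphism for a point.

Regard $\cB\oplus\cT^\ast$ as a differential graded algebra with $\cB$ in degree zero, $\cT^\ast$ in degree one, and differential $\delta$. Let $\mathfrak A$ be the algebra of smooth differential forms on $Z$ with values in it. We use the total degree, the Koszul sign rule and the differential $D=d+\delta$. Define $\Tr\colon\mathfrak A\to\Omega^\ast(Z)$ by evaluating the $\cT^\ast$-component at $1\in\cT$. Since $(a\ell)(1)=(\ell a)(1)$ and $\delta(a)(1)=0$, this map vanishes on graded commutators and satisfies $\Tr\circ D=d\circ\Tr$.

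These two properties are all that the Chern--Weil construction requires; see \cite[Chapitre I]{Karoubi}. The smooth sections of a bundle $\cE$ of $\cB$-modules form a finitely generated projective module over $C^\infty(Z,\cB)$, and so they admit a connection $\nabla$ with respect to $(\mathfrak A,D)$. The form $\Tr\exp(\frac{i}{2\pi}\nabla^2)$ is closed and of odd degree, and its class does not depend on $\nabla$. We get a natural homomorphism
\[\ch_\delta\colon K^0(Z;\cB)\to H^{\mathrm{odd}}(Z;\IC).\]
Using the tensor product connection we see that
\begin{equation}\label{eq:mult}
\ch_\delta(\xi\cdot[\cE])=\ch(\xi)\cup\ch_\delta[\cE]\quad\text{for }\xi\in K^0(Z).
\end{equation}

\begin{defn}
Identify $K_1(\cB)$ with the kernel of the restriction $K^0(S^1;\cB)\to K_0(\cB)$ to a point. We define $W\colon K_1(\cB)\to\IC$ by $W(u):=\int_{S^1}\ch_\delta(u)$.
\end{defn}

\begin{lem}\label{lem:products}
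For $\xi\in K^0(Z)$ and $a\in K_0(\cB)$ we have $\ch_\delta(\xi\cdot a)=0$. For $\eta\in K^1(Z)$ and $u\in K_1(\cB)$ we have $\ch_\delta(\eta\cdot u)=\pm W(u)\ch(\eta)$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:mult}, because a point has no odd cohomology. For the second, regard $\eta$ as an element of $K^0(S^1\times Z)$ and $u$ as an element of $K^0(S^1;\cB)$. By the definition of the product of two odd classes, their external product on $S^1\times S^1\times Z$ is, up to sign, the external product of the Bott class of $S^1\times S^1$ with $\eta\cdot u$. Apply \eqref{eq:mult} to both expressions and integrate over $S^1\times S^1$.
\end{proof}

\subsection{Lifting the Mishchenko bundle}

Let $f\colon Z\to B\Gamma$ be a map and $\tilde Z\to Z$ the corresponding principal $\Gamma$-covering. The Mishchenko bundle is $\mathcal L:=\tilde Z\times_\Gamma\Cr\Gamma$.

Choose a smooth function $\chi\ge0$ of compact support on $\tilde Z$ whose translates $\chi_x(z):=\chi(x^{-1}z)$ satisfy $\sum_{x\in\Gamma}\chi_x=1$. For an alternating $q$-cocycle $c$ the invariant form
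\[\omega_c:=\sum_{x_0,\ldots,x_q}c(x_0,\ldots,x_q)\,\chi_{x_0}\,d\chi_{x_1}\wedge\cdots\wedge d\chi_{x_q}\]
is the usual Whitney form representing $f^\ast[c]$. The cocycle identity and $\sum_xd\chi_x=0$ show that $\sum c(o,x_1,\ldots,x_q)\,d\chi_{x_1}\wedge\cdots\wedge d\chi_{x_q}$ does not depend on $o\in\Gamma$. Hence
\begin{equation}\label{eq:whitney}
\omega_c=\sum_{x_1,\ldots,x_q}c(1,x_1,\ldots,x_q)\,d\chi_{x_1}\wedge\cdots\wedge d\chi_{x_q}.
\end{equation}

\begin{thm}\label{thm:character}
There is a bundle $\cE$ of free $\cB$-modules of rank one over $Z$ with $\pi_\ast\cE\cong\mathcal L$ and
\[\ch_\delta[\cE]=-\Big(\frac{i}{2\pi}\Big)^{m+2}f^\ast\big([\phi]\cup[\sigma_1]\cup\cdots\cup[\sigma_m]\big).\]
\end{thm}

\begin{proof}
\emph{The bundle.} For $z\in\tilde Z$ and $\gamma\in\Gamma$ put
\[p(z):=\sum_y\chi_y(z)[1,y],\qquad h_\gamma(z):=\big(p(\gamma z)-\gamma p(z),\,\gamma\big).\]
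The first entry of $h_\gamma(z)$ is $\sum_y\chi_y(z)([1,\gamma y]-[\gamma,\gamma y])$, and its boundary is $[\gamma]-[1]$. So $h_\gamma(z)\in G$. The definition also gives $h_{\gamma\gamma'}(z)=h_\gamma(\gamma'z)h_{\gamma'}(z)$.

Locally we can write $h_\gamma(z)=e^{\hat v(z)}g$, where $g\in G$ is fixed and $v(z)$ is a smooth function with values in a finite-dimensional subspace of $V$. Thus $h_\gamma$ is a smooth function with values in $\cB$. By Lemma~\ref{lem:log} and the definition of $\delta$,
\begin{equation}\label{eq:dh}
(dh_\gamma)h_\gamma^{-1}=\big(d(\gamma^\ast p-\gamma p)\big)^{\wedge},\qquad \delta(h_\gamma)h_\gamma^{-1}=\ell_\gamma.
\end{equation}
Here $\gamma^\ast$ is the pull-back by $z\mapsto\gamma z$, and the hat is applied to the coefficients of a $V$-valued form.

Let $\cE$ be the quotient of $\tilde Z\times\cB$ by the action $\gamma(z,b)=(\gamma z,h_\gamma(z)b)$. Since $\pi(h_\gamma)=\gamma$, we have $\pi_\ast\cE\cong\mathcal L$.

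\emph{A connection.} On $\tilde Z$ put
\[\beta:=\sum_{x,y}\chi_x\,d\chi_y\,[x,y],\qquad \omega:=\beta-dp,\qquad \vartheta:=-\sum_u\chi_u\,\ell_u.\]
Both $\partial\beta$ and $\partial(dp)$ equal $\sum_yd\chi_y[y]$, so $\omega$ is a $V$-valued $1$-form. From $\gamma^\ast\beta=\gamma\beta$ we get $\gamma^\ast\omega=\gamma\omega-d(\gamma^\ast p-\gamma p)$. From \eqref{eq:conj} we get
\[\gamma^\ast\vartheta=-\sum_u\chi_u\,\ell_{\gamma u}=h_\gamma\vartheta h_\gamma^{-1}-\ell_\gamma.\]
By \eqref{eq:dh}, the element $A:=\hat\omega+\vartheta$, which has total degree one, therefore satisfies
\[\gamma^\ast A=h_\gamma Ah_\gamma^{-1}-(Dh_\gamma)h_\gamma^{-1}.\]
This says that $\nabla:=D+A$ descends to a connection on $\cE$.

\emph{The curvature.} By Lemma~\ref{lem:log} the coefficients of $\hat\omega$ are killed by $\delta$, and they commute with each other and with the coefficients of $\vartheta$. So $DA=dA$ and $A^2=0$, and we obtain
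\[\nabla^2=\hat\Omega+d\vartheta,\qquad \Omega:=d\omega=\sum_{x,y}d\chi_x\wedge d\chi_y\,[x,y].\]
The two summands commute and $(d\vartheta)^2=0$. Hence
\[\Tr\big((\nabla^2)^k\big)=k\Tr\big(\hat\Omega^{k-1}d\vartheta\big)=-k\sum_ud\chi_u\wedge\ell_u\big(\hat\Omega^{k-1}\big).\]
Forms of even degree commute, so by polarization \eqref{eq:powers} remains valid with $\Omega$ in place of $v$. The last expression thus vanishes unless $k=m+2$, and for $k=m+2$ it equals
\[-(m+2)!\,\Big(\sum_ud\chi_u\wedge\phi(1,u;\Omega)\Big)\wedge\sigma_1(\Omega)\wedge\cdots\wedge\sigma_m(\Omega).\]
By \eqref{eq:whitney} the sum in brackets is $\omega_\phi$, and $\sigma_i(\Omega)=\omega_{\sigma_i}$. The formula follows.
\end{proof}

\section{Index theory}

\subsection{Pairings}

Every element of $K_\ast(B\Gamma)$ comes from a finite complex, and every finite complex is homotopy equivalent to a compact manifold with boundary. So it has the form $f_\ast y$ for a map $f\colon Z\to B\Gamma$ as above and some $y\in K_\ast(Z)$. By definition, $\mu(f_\ast y)$ is the slant product of $[\mathcal L]\in K^0(Z;\Cr\Gamma)$ with $y$. If $y$ is the class of an elliptic operator, this is its higher index \cite{Kasparov}.

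\begin{thm}\label{thm:index}
Let $\phi,\sigma_1,\ldots,\sigma_m$ be as in Section~\ref{sec:algebra}. Then for every $x\in K_1(B\Gamma)$ we have
\[W\big(\pi_\ast^{-1}\mu(x)\big)=\pm\Big(\frac{i}{2\pi}\Big)^{m+2}\big\langle[\phi]\cup[\sigma_1]\cup\cdots\cup[\sigma_m],\ch x\big\rangle.\]
\end{thm}

\begin{proof}
The map $\pi_\ast$ is invertible by Proposition~\ref{prop:K}. Write $x=f_\ast y$ with $y\in K_1(Z)$, and let $\cE$ be the bundle of Theorem~\ref{thm:character}. By \eqref{eq:kuenneth} we have, rationally,
\[[\cE]=\sum_i\xi_i\cdot a_i+\sum_j\eta_j\cdot u_j\]
with $\xi_i\in K^0(Z)$, $a_i\in K_0(\cB)$, $\eta_j\in K^1(Z)$ and $u_j\in K_1(\cB)$. Applying $\pi_\ast$ gives the corresponding decomposition of $[\mathcal L]$. The classes $\xi_i$ pair trivially with the odd class $y$, and so $\mu(x)=\pm\sum_j\langle\eta_j,y\rangle\,\pi_\ast u_j$ rationally. With Lemma~\ref{lem:products} we conclude
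\[W\big(\pi_\ast^{-1}\mu(x)\big)=\pm\sum_j\langle\ch\eta_j,\ch y\rangle\,W(u_j)=\pm\langle\ch_\delta[\cE],\ch y\rangle.\]
Now insert the formula of Theorem~\ref{thm:character}.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $\deg c_0=3$ and $\deg c_i=2$ for all $i\ge1$, we choose alternating representatives of subexponential growth. By Theorem~\ref{thm:index} we may take for $I_c$ a constant multiple of $W\circ\pi_\ast^{-1}$ on $K_1$, and zero on $K_0$.

In general, let $c=c_0\cup\cdots\cup c_m$ and $k:=2m+3-\deg c$. Let $\theta_1,\ldots,\theta_k$ be the coordinate classes in $H^1(\IZ^k;\IC)$. Pull all classes back to $\Gamma\times\IZ^k$. Multiply $c_0$ by $3-\deg c_0$ of the $\theta_j$ and each other $c_i$ by $2-\deg c_i$ of them, using every $\theta_j$ exactly once. The new factors have subexponential growth and the degrees considered above. Their product is, up to sign, $c':=c\times(\theta_1\cup\cdots\cup\theta_k)$. Hence $c'$ pairs with the $K$-theory of $\Cr(\Gamma\times\IZ^k)=\Cr\Gamma\otimes\Cr\IZ^k$.

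Let $[T^k]\in K_k(B\IZ^k)$ be the class of the Dirac operator of the flat torus. Its Chern character is the fundamental class. The assembly map preserves external products, so for $x\in K_{\deg c}(B\Gamma)$ we have
\[I_{c'}\big(\mu(x)\otimes\mu[T^k]\big)=\big\langle c',\ch(x\times[T^k])\big\rangle=\pm\langle c,\ch x\rangle,\]
with a sign independent of $x$. We define $I_c(a):=\pm I_{c'}(a\otimes\mu[T^k])$ on $K_{\deg c}(\Cr\Gamma)$, and $I_c:=0$ in the other parity.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem B]
In each of the three cases, $H^\ast(\Gamma;\IC)$ is concentrated in degrees at most three and all its classes have subexponential growth. In the second and third case this is Lemma~\ref{lem:fillings}. In the first case we use the theorem of Ogle \cite{Ogle} and Meyer \cite{Meyer}: if a group has a synchronous combing of polynomial length, as automatic groups do, then all its complex cohomology classes have representatives of polynomial growth.

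Suppose that $\mu(x)$ is a torsion element. By Theorem A we get $\langle c,\ch x\rangle=0$ for every class $c$. So $\ch x=0$, which means that $x$ is a torsion element.
\end{proof}

For a closed oriented manifold $M$, let $[D]\in K_\ast(M)$ be the class of the signature operator. The homogeneous components of $\ch[D]$ are those of $L(M)\cap[M]$ multiplied by powers of $2$. So for $c$ as in Theorem A there is a non-zero constant $\kappa$, depending only on $\dim M$ and $\deg c$, with
\begin{equation}\label{eq:signature}
I_c\big(\mu(f_\ast[D])\big)=\kappa\,\langle L(M)\cup f^\ast c,[M]\rangle.
\end{equation}

\begin{proof}[Proof of Application C]
The class $\mu(f_\ast[D])\in K_\ast(\Cr\Gamma)\otimes\IQ$ is an oriented homotopy invariant; see Kasparov \cite{Kasparov} and Kaminker--Miller \cite{KM}. The first claim therefore follows from \eqref{eq:signature}. For the second claim we replace $\Gamma$ by the image of $\pi_1(M)$. This group is finitely generated, and a bounded class restricts to a bounded class on it.
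\end{proof}

\begin{proof}[Proof of Application D]
If zero is not in the spectrum, then the signature operator twisted by $\mathcal L$ is invertible and its index $\mu(f_\ast[D])$ vanishes; see Lott \cite{Lott}. By \eqref{eq:signature} all the higher signatures in question then vanish.

Now let $(M^{2n},\varpi)$ be a closed symplectic manifold such that $[\varpi]$ vanishes on $\pi_2(M)$. By Hopf's theorem, $[\varpi]=f^\ast\sigma$ for a class $\sigma\in H^2(\pi_1(M);\IC)$. If the Dehn function is subexponential, then $\sigma$ has subexponential growth by Lemma~\ref{lem:fillings}. So $\sigma^n$ is a product as in Theorem A, and its higher signature is $\int_M\varpi^n\neq0$.
\end{proof}

\section{Final remarks and open questions}\label{sec:final}

\subsection{Higher degrees}

Our argument works because, once the base point of a closed path is fixed, each cocycle is felt through a function of a single further edge. Such a function acts as a multiplication operator.

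For a cocycle of degree four the same recipe produces a cyclic $2$-cocycle on $\IC G$. It involves a function of two further places on the path, which multiplies the matrix of an operator entry by entry. The operator norm does not control such a product, even if the function is bounded. The same difficulty arises for the product of two classes of degree three. We do not know whether this is only a limitation of the method.

\begin{question}
Does every cohomology class of subexponential growth, or at least every bounded class, pair with $K_\ast(\Cr\Gamma)$?
\end{question}

A positive answer to the first part would give the strong Novikov conjecture for all automatic groups.

\subsection{Coarse and rough classes}

Invariance entered through the fact that $\ell_s$ is a single matrix coefficient. For a coarse cohomology class one has to sum such coefficients over all base points in a large ball, and this brings back the volume growth. We therefore make no claim about removing the growth assumption from \cite[Theorem A]{Engel} for coarse classes. For the rough classes obtained by averaging over a F{\o}lner sequence the sum becomes a mean, and the situation looks closer to the one treated here.

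\begin{question}
Let $M$ be a polynomially contractible manifold of bounded geometry with a F{\o}lner sequence. Do the rough classes obtained by averaging bounded closed forms pair with the $K$-theory of the uniform Roe algebra, whatever the volume growth of $M$?
\end{question}

\subsection{Exponential growth}

Theorem A and \cite{OAI} together show that in degree two the validity of the strong Novikov conjecture depends on the growth of the class. For the maximal $C^\ast$-algebra no growth condition is needed in that degree \cite{HS}.

\begin{question}
Does every class of degree three, of arbitrary growth, pair with the $K$-theory of the maximal group $C^\ast$-algebra?
\end{question}

\end{document}
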